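# Transcendental Néron–Tate heights, and the rank of $p$-adic height pairings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that transcendental Néron–Tate heights exist. If $P,Q$ are independent rational points on an elliptic curve over $\mathbb Q$, then one of $\hat h(P),\hat h(Q),\hat h(P+Q)$ is transcendental. More generally, almost all rational points have transcendental height on any abelian variety over $\mathbb Q$ whose rank exceeds its dimension. The same argument shows that the cyclotomic $p$-adic height pairing of an elliptic curve over $\mathbb Q$ of rank $r$ has rank at least $r/2-1$, for every prime $p$.

## 1. Introduction

### The problem and previous results

Silverman has conjectured that the canonical height of an algebraic point under a rational map over $\overline{\mathbb Q}$ is zero or transcendental. He has also asked when its exponential is algebraic [Ng, Conjecture 1.1, Problem 1.2]. The conjecture originates in the case of Néron–Tate heights on elliptic curves.

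Nguyen [Ng] answered the second question for polynomial maps and proved irrationality results for their heights. These results do not cover elliptic curves. To my knowledge, no elliptic curve was known to have an algebraic point of transcendental, or even irrational, height. We settle this existence problem.

On the $p$-adic side, Schneider [Sc] conjectured that the cyclotomic height pairing is non-degenerate. For elliptic curves over $\mathbb Q$ of positive rank, it is known to be non-zero for CM curves (Bertrand [Be1]) and at supersingular primes (Bernardi–Perrin-Riou [BPR]). Burungale–Disegni [BD] survey the problem and prove generic non-vanishing for CM abelian varieties. Adachi–Katagiri–Shii [AKS] show in considerable generality that one of the two heights attached to the Frobenius eigenlines is non-zero. They note that non-vanishing remains open at ordinary primes. For a given curve, these results bound the rank of the pairing below only by $1$.

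### New results

Put $\langle x,y\rangle=\hat h(x+y)-\hat h(x)-\hat h(y)$ and
$$\mathcal E=\{\beta+\lambda\in\mathbb C:\ \beta\in\overline{\mathbb Q},\ e^{\lambda}\in\overline{\mathbb Q}\}.$$
This is a $\mathbb Q$-vector space. If $t\notin\mathcal E$, then both $t$ and $e^t$ are transcendental. "Independent" means linearly independent over $\mathbb Z$.

**Theorem 1.** *Let $E/\mathbb Q$ be an elliptic curve. Let $P,Q\in E(\mathbb Q)$ be independent and let $R\in E(\mathbb Q)$ have infinite order. Then at least one of $\langle P,R\rangle$, $\langle Q,R\rangle$ lies outside $\mathcal E$. In particular, at least one of $\hat h(P),\hat h(Q),\hat h(P+Q)$ lies outside $\mathcal E$.*

For example, one of the points $(0,0)$, $(1,0)$, $(-2,-1)$ on the rank two curve $y^2+y=x^3+x^2-2x$ has transcendental height.

**Theorem 2.** *Let $A/\mathbb Q$ be an abelian variety of dimension $g$, with the height attached to a symmetric ample line bundle $L$. Let $P_1,\dots,P_r$ and $Q_1,\dots,Q_s$ be two families in $A(\mathbb Q)$, each independent, with $r\ge s\ge1$. Assume that either*

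* *(I) $r=s$ and $P_i=Q_i$ for all $i$, or*
* *(II) $A$ is geometrically simple.*

*Then for every $r\times s$ matrix $\Xi$ with entries in $\mathcal E$,*
$$\operatorname{rank}\big((\langle P_i,Q_j\rangle)-\Xi\big)\ \ge\ \frac{rs-g^2}{r+s+2g}.$$
*In case (I) the right side equals $(r-g)/2$.*

**Corollary 3.**

*(a) Let $A$ be an abelian variety over a number field $F$, with a symmetric ample line bundle, and suppose $\operatorname{rank}A(F)>[F:\mathbb Q]\dim A$. There is a non-zero rational quadratic form $q$ on $A(F)\otimes\mathbb Q$ such that $\hat h(P)\notin\mathcal E$ whenever $q(P)\ne0$. Thus the points of transcendental height have density one.*

*(b) Every elliptic curve over $\mathbb Q$ has an algebraic point of transcendental height.*

*(c) The Mordell–Weil lattice of an elliptic curve over $\mathbb Q$ of rank at least $3$ is never similar to an integral lattice.*

**Theorem 4.** *Let $E/\mathbb Q$ have rank $r$ and let $p$ be any prime. For every splitting of the Hodge filtration, the cyclotomic $p$-adic height pairing on $E(\mathbb Q)$ has rank at least $r/2-1$. If $r\ge3$ it is non-zero, and in the normalization of §5 it takes a transcendental value.*

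*The rank is at least $r/2$ for all splittings but at most one. At a good supersingular prime it is at least $r/2$ for both Frobenius splittings.*

So on every curve of rank at least $3$, with or without CM, the canonical $p$-adic height is non-zero at every ordinary prime.

The full conjectures remain open. We prove nothing about the rational points of a rank one curve, and we do not decide which of the three heights in Theorem 1 is transcendental.

### The idea

The key point of [AKS] is that heights attached to two splittings differ by a product of logarithms. A change of splitting therefore affects only a function of $\log x$. This also holds at the real place, where the Néron–Tate height corresponds to an eigenspace of complex conjugation.

We know nothing about the arithmetic nature of that splitting, but we can absorb it into an analytic function of $g$ variables. This gives *integers*
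$$w(x)=\Phi(\log x)\,e^{\kappa h(x)}.$$
If the heights were algebraic and the rank exceeded $g$, a matrix built from the numbers $w(x+y)$ would be too close to a matrix of small rank.

The integers $w(x)$ are variants of Stange's elliptic nets [St]. The description of heights through extensions by tori is due to Bloch [Bl], and Bertrand brought it into transcendence theory [Be1, Be2]. I have not had access to [Be2], which concerns orthogonality. I claim no priority for the special case $\langle P,R\rangle=\langle Q,R\rangle=0$ of Theorem 1, or for its consequence 3(c). We use Laurent's interpolation determinants [La] in the manner of Waldschmidt [Wa], together with Philippon's zero estimate [Ph].

## 2. Integers attached to rational points

Replacing $L$ by a power, assume that it is very ample. Let $\mathcal A/\mathbb Z$ be the identity component of the Néron model. The group $\mathcal A(\mathbb Z)$ has finite index in $A(\mathbb Q)$.

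Each power $\mathcal A^k$ is regular, and its closed fibres are irreducible principal divisors. Hence $\operatorname{Pic}\mathcal A^k=\operatorname{Pic}A^k$, and the only units on $\mathcal A^k$ are $\pm1$.

Extend $L$ to a line bundle $\mathcal L$ on $\mathcal A$. For $x\in\mathcal A(\mathbb Z)$ let $e_x$ be a generator of $x^*\mathcal L$, which is unique up to sign. Rigidify $L$ by $e_0$. The isomorphism in the theorem of the cube extends to $\mathcal A^3$, so it identifies
$$e_{x+y+z}\otimes e_x\otimes e_y\otimes e_z\quad\text{with}\quad\pm\, e_{x+y}\otimes e_{x+z}\otimes e_{y+z}.\tag{1}$$

Choose sections $\theta_0,\dots,\theta_g$ of $\mathcal L$ such that $\theta_0(0)\ne0$ and $\theta_1/\theta_0,\dots,\theta_g/\theta_0$ are algebraically independent. Fix an even integer $\kappa>0$ and put
$$w_j(x)=(\theta_j(x)/e_x)^\kappa\in\mathbb Z\qquad(x\in\mathcal A(\mathbb Z)).$$

The height $\hat h$ is the sum of the local heights for the canonical metrics [BG, §9.5]. At a finite place the canonical norm of $e_x$ is $1$. Indeed, its logarithm is bounded on the compact group of local integral points of $\mathcal A$, and is multiplied by $4$ when $x$ is doubled. Thus $\hat h(x)=-\log\|e_x\|$ for the canonical archimedean metric, and
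$$w_j(x)=\|\theta_j(x)\|^\kappa e^{\kappa\hat h(x)}\le c\,e^{\kappa\hat h(x)}.\tag{2}$$

Choose coordinates on $\operatorname{Lie}A(\mathbb R)$ so that the logarithm is an isomorphism $\ell:A(\mathbb R)^0\to\mathbb R^g/\mathbb Z^g$.

**Lemma 5.** *Let $\kappa=2$. There are entire $\mathbb Z^g$-periodic functions $\Phi_j$ on $\mathbb C^g$ such that $|\Phi_j(z)|\le e^{c(1+|\operatorname{Im}z|^2)}$ and*
$$w_j(x)=\Phi_j(\ell x)\,e^{\kappa\hat h(x)}\qquad(x\in\mathcal A(\mathbb Z)\cap A(\mathbb R)^0).$$

*Proof.* By the Appell–Humbert theorem, there are a Hermitian form $H$, linear in its first variable, and entire functions $\vartheta_j$ such that
$$\|\theta_j(\exp z)\|=|\vartheta_j(z)|e^{-\pi H(z,z)/2}.$$
Put
$$\Phi_j(z)=\vartheta_j(z)\,\overline{\vartheta_j(\bar z)}\,e^{-\pi H(z,\bar z)}.$$
This function is entire. On $\mathbb R^g$ it equals $\|\theta_j(\exp z)\|^2$, so it is periodic by the identity theorem. Since $\|\theta_j\|$ is bounded,
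$$|\Phi_j(z)|\le c\,e^{\pi H(z-\bar z,\,z-\bar z)/2}.$$
The formula for $w_j$ follows from (2). ∎

## 3. A matrix of full rank

### Reductions and notation

In Theorem 2 we may multiply all the points by the same positive integer, rescaling $\Xi$ accordingly. So assume $P_i,Q_j\in\mathcal A(\mathbb Z)$.

In case (I) we may also assume that the $P_i$ generate a Zariski dense subgroup. To arrange this, pass to multiples and replace $A$ by the identity component of the Zariski closure. That subvariety is defined over $\mathbb Q$, and the replacement can only increase $(r-g)/2$.

Identify $x\in\mathbb Z^r$ with $\sum x_iP_i$ and $y\in\mathbb Z^s$ with $\sum y_jQ_j$. Then $x+y$ denotes a sum in $A$. Write $[n]=\{0,\dots,n\}$.

Fix $r\times s$ matrices $\beta$ over $\overline{\mathbb Q}$ and $\alpha$ over $\overline{\mathbb Q}^\times$. Put $\alpha(x,y)=\prod_{i,j}\alpha_{ij}^{x_iy_j}$. For a large integer $m$ set
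$$S=m^{g+s},\qquad D=m^{r-s},\qquad T=DS^2,\qquad\text{so that}\quad D^g(DS)^s=S^r.\tag{3}$$
The letter $c$ denotes positive constants independent of $m$.

For each $y\in[DS]^s$ fix a decomposition $y=y^{(1)}+\dots+y^{(D)}$ with $y^{(k)}\in[S]^s$. Given a positive integer $K$, define a matrix $\mathfrak M$ as follows.

* The rows are indexed by $(x,\tau)$, with $x\in[KS]^r$, $\tau\in\mathbb N^s$ and $|\tau|\le KT$.
* The columns are indexed by $(y,\mu,\eta)$, with $y\in[DS]^s$, $\mu\in\mathbb N^{g+1}$, $|\mu|=D$, $\eta\in\mathbb N^s$ and $|\eta|\le T$.
* With variables $v=(v_1,\dots,v_s)$, the entry is
$$\alpha(x,y)^{-1}\prod_{k=1}^Dw_0(x+y^{(k)})\prod_{j=0}^gw_j(x)^{\mu_j}\cdot\big[(\partial_v+y)^\tau v^\eta\big]_{v=x\beta}.\tag{4}$$

By (3), the number of columns is $N\asymp S^rT^s$.

**Proposition 6.** *There is a $K$, independent of $m$, such that $\mathfrak M$ has rank $N$.*

We use the following form of [Ph, Théorème 2.1].

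**Zero estimate.** *Let $\mathbb G$ be a connected commutative algebraic group of dimension $d$ over $\mathbb C$, with a fixed embedding in projective space. There is a constant $c_0$, depending only on the embedded group, with the following property. Let $W\subset\operatorname{Lie}\mathbb G$ be a subspace and let $\Sigma\subset\mathbb G(\mathbb C)$ be a finite set containing $0$. Suppose that a form of degree $\Delta$, not identically zero on $\mathbb G$, vanishes to order $>dT'$ along $W$ at every sum of $d$ elements of $\Sigma$. Then there is a connected algebraic subgroup $\mathbb G'\ne\mathbb G$ such that*
$$(T')^{\dim W/(W\cap\operatorname{Lie}\mathbb G')}\cdot\#\big((\Sigma+\mathbb G')/\mathbb G'\big)\le c_0\,\Delta^{\operatorname{codim}\mathbb G'}.$$

### Proof of Proposition 6

**Step 1: the group.** Put $M=L^{\otimes\kappa}$, $t_j=\theta_j^\kappa$ and $\varepsilon_x=e_x^{\kappa}$. Let $\mathcal P$ be the $\mathbb G_m$-torsor on $A\times A$ with fibres
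$$\mathcal P_{a,b}=(M_{a+b}\otimes M_a^{-1}\otimes M_b^{-1})\smallsetminus\{0\}.$$
The cube isomorphism makes $\mathcal P$ a biextension, so it has a partial group law in each variable. Since $\kappa$ is even, (1) shows that
$$\varepsilon_{x,y}=\varepsilon_{x+y}\otimes\varepsilon_x^{-1}\otimes\varepsilon_y^{-1}$$
is multiplicative in each variable.

Let $G$ be the fibre product over $A$ of the groups $\mathcal P|_{A\times\{Q_j\}}$. It is an extension
$$1\to\mathbb G_m^s\to G\xrightarrow{\ \pi\ }A\to0.$$
For $\gamma=(\gamma_j)\in G$ above $a$ and $y\in\mathbb Z^s$, the second partial law defines $\gamma(y)=\prod\gamma_j^{y_j}\in\mathcal P_{a,y}$.

Define a homomorphism $\mathbb Z^r\to G(\overline{\mathbb Q})$, $x\mapsto\tilde x$, by
$$\tilde x_j=\Big(\prod_i\alpha_{ij}^{x_i}\Big)\varepsilon_{x,Q_j}.$$
Then $\tilde x(y)=\alpha(x,y)\varepsilon_{x,y}$.

**Step 2: the columns as sections.** The formula
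$$F_y(\gamma)=t_0(a+y)\otimes\gamma(y)^{-1}\otimes\varepsilon_y^{-1}\in M_a\qquad(a=\pi\gamma)$$
defines a non-zero section of $\pi^*M$. It satisfies
$$F_y(\zeta\gamma)=\zeta^{-y}F_y(\gamma)\quad(\zeta\in\mathbb G_m^s),\qquad F_y(\tilde x)=\alpha(x,y)^{-1}w_0(x+y)\,\varepsilon_x.$$

On $\mathbb G=\mathbb G_a^s\times G$ consider the sections
$$v^\eta\prod_kF_{y^{(k)}}\prod_jt_j^{\mu_j}\tag{5}$$
of the pull-back of $M^{2D}$. They are linearly independent. Indeed, different $y$ give different characters of $\mathbb G_m^s$, and for fixed $y$ the monomials $v^\eta t^\mu$ are independent.

Evaluate (5) at $(x\beta+\xi,\ e^{-\xi}\tilde x)$, where $\xi\in\mathbb C^s$, and apply $\partial_\xi^\tau$ at $\xi=0$. The result is the entry (4) times $\varepsilon_x^{2D}$.

Suppose that the columns of $\mathfrak M$ are dependent. Then some non-zero combination $F$ of the sections (5) vanishes to order $>KT$ along $\xi\mapsto(\xi,e^{-\xi})$ at all the points $(x\beta,\tilde x)$ with $x\in[KS]^r$.

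**Step 3: balancing the degrees.** Compactify $G$ to the associated $(\mathbb P^1)^s$-bundle $\overline G$ over $A$. Its boundary divisor $G_\infty$ is relatively ample. Fix $a_1,a_2\ge1$ such that
$$\mathcal H=\pi^*M^{a_1}\otimes\mathcal O(a_2G_\infty)$$
gives a projectively normal embedding. Embed $\mathbb G\subset\mathbb P^s\times\overline G$ by the Segre map. This embedding is independent of $m$.

Put $F^*(v,\gamma)=F(v,S\gamma)$, where $S\gamma$ is the $S$-th multiple in $G$. Since $[S]^*M\simeq M^{S^2}$, this is a polynomial in $v$ of degree at most $T$ whose coefficients are sections of $\pi^*M^{2T}$.

The torus characters occurring in $F^*$ are $\zeta^{-Sy}$, with $0\le Sy_j\le T$. So its poles along $G_\infty$ have order at most $T$. The coefficients of $t_0^{2T(a_1-1)}F^*$ are therefore sections of $\mathcal H^{2T}$. Hence this product is given by a form of degree $2T$ that is not identically zero on $\mathbb G$.

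Take $K=dC$, where $d=\dim\mathbb G$ and $C$ is an integer with $C>c_1:=\max(1,2^dc_0)$. Apply the zero estimate with $T'=CT$, with $W$ tangent to $\xi\mapsto(\xi,e^{-\xi/S})$, and with
$$\Sigma=\{(x\beta,\gamma):x\in[CS]^r,\ S\gamma=\tilde x\}.$$

A vector group and a semi-abelian variety have no non-trivial common subquotient. So the resulting subgroup is a product $\mathbb G'=V'\times G'$. Put
$$B=\pi(G'),\quad u=s-\dim V',\quad g'=\dim A/B,\quad s'=s-\dim(G'\cap\mathbb G_m^s).$$
Then $\operatorname{codim}\mathbb G'=u+g'+s'>0$. Since $W$ surjects onto $\operatorname{Lie}\mathbb G_a^s$, the exponent of $T'$ in the zero estimate is at least $u$.

Let $\nu$ be the size of the image of $[CS]^r$ in $A/B$. As $G'$ is divisible, $G[S]$ surjects onto $(G/G')[S]$, which has order $S^{2g'+s'}$. So the image of $\Sigma$ in $G/G'$ has at least $S^{2g'+s'}\nu$ elements. The zero estimate gives
$$(CT)^uS^{2g'+s'}\nu\le c_0(2T)^{u+g'+s'},$$
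and therefore
$$C^u\nu\le c_1D^{g'}(DS)^{s'}.\tag{6}$$

**Step 4: excluding the subgroup.** Let $Y'\subset\mathbb Z^s$ be the group of characters trivial on $G'\cap\mathbb G_m^s$. It has rank $s'$.

For $y\in Y'$, the map $\gamma\mapsto\gamma(y)$ on $G'$ descends to a section of $\mathcal P|_{B\times\{y\}}$. If moreover $y\in B$, this says that translation by $y$ preserves the class of the ample bundle $M|_B$. Then $y$ is torsion, so $y=0$. Thus
$$Y'\ \text{injects into}\ A/B.\tag{7}$$

*Case (I).* Here $D=1$. Let $r'$ be the rank of the image of $\mathbb Z^r$ in $A/B$. Then $\nu\ge(CS)^{r'}$, and $r'\ge s'$ by (7). So (6) gives $C^{u+r'}\le c_1$, which forces $u=r'=s'=0$. Zariski density then gives $B=A$. This contradicts $u+g'+s'>0$.

*Case (II).* If $B=A$, then $g'=0$, and $s'=0$ by (7). Hence $u\ge1$, and (6) gives $C\le c_1$. If $B=0$, then (6) and (3) give $(CS)^r\le c_1S^r$. Both conclusions contradict $C>c_1$. ∎

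### Distance from matrices of small rank

Fix $K$ as in Proposition 6. Put
$$U=T\log S,\qquad J=\lfloor T(\log S)^2\rfloor.$$
Embed $\overline{\mathbb Q}$ in $\mathbb C$ or in $\mathbb C_p$. Call a quantity *negligible* if its absolute value is at most $e^{cU}2^{-J}$.

**Lemma 7.** *Suppose $\mathfrak M=\mathfrak M_0+\mathfrak M_1$, where all entries of $\mathfrak M_1$ are negligible. If $m$ is large, then $\operatorname{rank}\mathfrak M_0>N/2$.*

*Proof.* The entries (4) lie in a fixed number field. We bound their factors.

* By (2), the product of the $2D$ integers $w_j$ is at most $e^{cDS^2}=e^{cT}$.
* The exponents in $\alpha(x,y)$ are at most $KT$.
* The polynomial $(\partial_v+y)^\tau v^\eta$ has degree at most $T$. Its coefficients are integers whose absolute values sum to at most $(T+DS)^{KT}$.

So the entries have a common denominator at most $e^{cU}$, and all their conjugates are bounded by $e^{cU}$.

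By Proposition 6 there is a non-zero $N\times N$ minor $\delta$. Since $\log N\le c\log S$, clearing denominators and taking the norm gives $|\delta|\ge e^{-cNU}$ at the chosen place.

Suppose $\operatorname{rank}\mathfrak M_0\le N/2$. Expand $\delta$ multilinearly in its columns. Each non-zero term among the $2^N$ terms uses at least $N/2$ columns of $\mathfrak M_1$. Hence
$$|\delta|\le e^{cNU}2^{-JN/2}.$$
This is impossible for large $m$, because $J/U\to\infty$. ∎

## 4. The real place

### Proof of Theorem 2

Take $\kappa=2$. Passing to multiples, assume that all the points lie in $A(\mathbb R)^0$. Write $\kappa\Xi=\beta+\lambda$, where $\beta_{ij}$ and $\alpha_{ij}=e^{\lambda_{ij}}$ are algebraic. Put
$$Z=\kappa(\langle P_i,Q_j\rangle)-\beta-\lambda,\qquad n=\operatorname{rank}Z.$$

We use Lemma 5 and the identity $(\partial_v+y)^\tau v^\eta=e^{-v\cdot y}\partial_v^\tau(v^\eta e^{v\cdot y})$. They show that the entry (4) equals
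$$\rho(x)\rho'(y)\cdot\Theta_{y,\mu}(\ell x)\cdot e^{xZy}\cdot\big[\partial_v^\tau(v^\eta e^{v\cdot y})\big]_{v=x\beta},\tag{8}$$
where
$$\rho(x)=e^{2\kappa D\hat h(x)},\qquad\rho'(y)=e^{\kappa\sum_k\hat h(y^{(k)})},$$
$$\Theta_{y,\mu}(z)=\prod_k\Phi_0(z+\ell y^{(k)})\prod_j\Phi_j(z)^{\mu_j}.$$

The matrix $(\rho(x)\rho'(y))$ has rank one and entries at most $e^{cT}$. We show that each of the other three factors is bounded by $e^{cU}$ and differs negligibly from a matrix of small rank.

**The periodic factor.** The translations $\ell y^{(k)}$ are real, so
$$|\Theta_{y,\mu}(z)|\le e^{c_2D(1+|\operatorname{Im}z|^2)}$$
for a constant $c_2$. Compute the Fourier coefficient of index $k\in\mathbb Z^g$ on the contour $\operatorname{Im}z=-\pi k/(c_2D)$. Its absolute value is at most
$$\exp\Big(c_2D-\frac{\pi^2|k|^2}{c_2D}\Big).$$
On $\mathbb R^g$, the terms with $|k|^2>c_2DJ$ therefore contribute at most $e^{cD-J}$. The remaining terms give a matrix of rank at most $c(DJ)^{g/2}$.

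**The factor $e^{xZy}$.** We have $|xZy|\le cT$ and $J/T\to\infty$. Replacing the exponential by its Taylor polynomial of degree $J$ causes an error at most $2^{-J}$. Each column is then a polynomial of degree at most $J$ in $n$ fixed linear forms in $x$. So the resulting matrix has rank at most $(J+1)^n$.

**The derivative factor.** On the unit polydisc about $x\beta$ we have $|v\cdot y|\le cT$ and $|v^\eta|\le e^{cU}$. Also $\tau!\le e^{cU}$. By Cauchy's inequality, this factor is at most $e^{cU}$. For the same reason, replacing $e^{v\cdot y}$ by its Taylor polynomial of degree $J$ causes a negligible error.

After this replacement, each column is a polynomial in $v$ of degree at most $J+T$, and each row is a linear functional on such polynomials. So the rank is at most $(J+T+1)^s$.

**Conclusion.** The rank of an entrywise product of matrices is at most the product of their ranks. Thus $\mathfrak M$ differs negligibly from a matrix of rank at most $c(DJ)^{g/2}J^{n+s}$. Lemma 7 gives
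$$S^rT^s\le c(DJ)^{g/2}J^{n+s},$$
and hence
$$S^r\le c\,(DS)^g(DS^2)^n(\log S)^c.$$
By (3), $DS=m^{r+g}$ and $DS^2=m^{r+s+2g}$. Letting $m\to\infty$ yields
$$r(g+s)\le g(r+g)+n(r+s+2g).$$
This is the claimed inequality. ∎

### Proof of Theorem 1

Apply case (II) with $g=1$, $r=2$, $s=1$. The lower bound is $1/5>0$, so the two pairings cannot both lie in $\mathcal E$. For the last assertion take $R=P$. ∎

### Proof of Corollary 3

(a) Weil restriction to $\mathbb Q$, with the norm of the line bundle, preserves the Mordell–Weil group. It multiplies both the dimension and the absolute height by $[F:\mathbb Q]$. By case (I), some point $P_0$ has $\hat h(P_0)\notin\mathcal E$. Choose a $\mathbb Q$-linear map $\varphi:\mathbb C\to\mathbb Q$ that kills $\mathcal E$ but not $\hat h(P_0)$. Take $q=\varphi\circ\hat h$.

(b) By Mestre [Me, Corollaire 1], every rational number is the $j$-invariant of an elliptic curve over $\mathbb Q$ of rank at least $2$. Isomorphisms over $\overline{\mathbb Q}$ preserve $\hat h$, so Theorem 1 applies.

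(c) Otherwise the orthogonal complement of a non-torsion point $R$ would contain two independent points. This contradicts Theorem 1. ∎

## 5. The $p$-adic place

Now let $\ell$ denote the $p$-adic logarithm of $A$, and normalize $\log_pp=0$. Call a quadratic form $h:A(\mathbb Q)\to\mathbb C_p$ a *cyclotomic height* for $L$ if there is a power series $\psi$, convergent near $0$, such that
$$h(x)=\log_p(\theta_0(x)/e_x)-\psi(\ell x)\tag{9}$$
for all $x\in\mathcal A(\mathbb Z)$ that are $p$-adically close to $0$.

This is the usual decomposition into local heights [MT, Za]. The first term is the contribution of the primes other than $p$. The second is the local height at $p$, and only it depends on the splitting. Condition (9) is independent of the choice of $\theta_0$. By the Néron mapping property, it passes to abelian subvarieties.

For an elliptic curve we can check (9) directly. Take a minimal Weierstrass model, $L=\mathcal O(3\cdot O)$, and $\theta_0$ the projective coordinate $Y$. Let $\sigma$ be the formal Weierstrass sigma function. Up to a non-zero normalizing factor, the heights attached to the various splittings are [MTT, BPR]
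$$h_b(P)=3\log_p\frac{d(P)}{\sigma(\ell P)}+\frac b2(\ell P)^2.\tag{10}$$
Here $P\in\mathcal A(\mathbb Z)$ is near $0$, the integer $d(P)^2$ is the denominator of its $x$-coordinate, and $b$ parametrizes the splitting. We have $\theta_0(P)/e_P=\pm y(P)d(P)^3$. Also $y\sigma^3$ is a convergent power series with non-zero constant term. So (9) holds.

Write $\langle x,y\rangle_p=h(x+y)-h(x)-h(y)$.

**Theorem 8.** *Let $h$ be a cyclotomic height on $A/\mathbb Q$, and let $P_1,\dots,P_r\in A(\mathbb Q)$ be independent. For every $r\times r$ matrix $\Xi$ over $\overline{\mathbb Q}$, the $r\times(r+g)$ matrix*
$$\big(\ \langle P_i,P_j\rangle_p-\Xi_{ij}\ \big|\ \ell P_i\ \big)$$
*has rank $n\ge r/2$.*

*Proof.* Take $\kappa=2(p-1)$. For $x\in\mathcal A(\mathbb Z)$ near $0$, the quotient
$$u=\frac{\theta_0(x)/e_x}{\theta_0(0)/e_0}$$
lies in $\mathbb Z_p^\times$. Therefore $u^\kappa=\exp(\kappa\log_pu)$. By (9), for $x$ sufficiently near $0$,
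$$w_j(x)=\Phi_j(\ell x)\exp(\kappa h(x)),\tag{11}$$
where
$$\Phi_j(z)=w_0(0)\,\big((\theta_j/\theta_0)(\exp z)\big)^\kappa\exp\big(\kappa(\psi(z)-\psi(0))\big).$$
These series converge on a closed polydisc of some radius $R_0>0$.

Use case (I) of §3 with $\alpha_{ij}=1$ and $\beta=\kappa\Xi$. Then $D=1$ and $T=S^2$. Multiplying the $P_i$ by a positive integer and $\Xi$ by its square does not change $n$. Neither does passing to an abelian subvariety containing the points. So we may assume, in addition to the reductions of §3, that:

* (11) holds on the group generated by the $P_i$, and $|\ell P_i|\le R_0/p$;
* the entries of $\beta$, and the values of $\kappa h$ on this group, have absolute value at most $p^{-2}$.

Then (8) holds in $\mathbb C_p$, with $h$ in place of $\hat h$ and $Z=\kappa(\langle P_i,P_j\rangle_p)-\beta$. Moreover $|\rho\rho'|=1$.

The two middle factors of (8) have product
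$$\Phi_0(\ell x+\ell y)\,\Phi_j(\ell x)\,\exp(xZy),$$
where $j$ is determined by $\mu$. Truncate these three series at degree $J$. The error is at most $cp^{-J}$. Each column becomes a polynomial of degree at most $3J$ in the linear forms $\ell x$ and $xZ$, which span a space of dimension $n$. The resulting matrix has rank at most $(3J+1)^n$.

For the last factor of (8), we have
$$\Big|\big[\partial_v^\tau\big(v^\eta(v\cdot y)^k/k!\big)\big]_{v=x\beta}\Big|\le p^kp^{-2(k-|\tau|)}\le p^{2KT-k}.$$
So this factor is at most $e^{cT}$, and discarding the terms with $k>J$ causes a negligible error. As in §4, what remains has rank at most $(J+T+1)^r$.

Lemma 7 now gives $S^rT^r\le cJ^{n+r}$. Thus $S^r\le cS^{2n}(\log S)^c$, and so $r\le2n$. ∎

### Proof of Theorem 4

Choose independent points $P_1,\dots,P_r$. Let $H_b$ be the Gram matrix of $h_b$, and let $\mathbf l$ be the column vector $(\ell P_i)$. Deleting the last column in Theorem 8 gives
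$$\operatorname{rank}(H_b-\Xi)\ge r/2-1$$
for every algebraic $\Xi$. Taking $\Xi=0$ gives the first assertion. For $r\ge3$ the bound is positive, so $H_b$ has a transcendental entry.

By (10), the difference formula reads
$$H_b-H_{b'}=(b-b')\,\mathbf l\,\mathbf l^{t}.$$
Suppose $\operatorname{rank}H_b<r/2$. By Theorem 8, $\mathbf l$ is not in the column space of the symmetric matrix $H_b$. So there is a vector $x$ with $H_bx=0$ and $\mathbf l^tx=1$. If the same holds for $b'$, with vector $x'$, then
$$0=x'^{\,t}(H_b-H_{b'})x=b-b'.$$
Hence at most one splitting gives rank less than $r/2$.

At a good supersingular prime, $X^2-a_pX+p$ is Eisenstein over $\mathbb Q_p$. The two Frobenius splittings are therefore distinct and conjugate over $\mathbb Q_p$. Their Gram matrices are conjugate, so they have the same rank. They cannot both be exceptional, so both ranks are at least $r/2$. ∎
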